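\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bE}{\bar{E}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
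\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\tob}{\widetilde{\operatorname{ob}}}
\newcommand{\ev}{\mathrm{ev}}

\title{$G$-kernels of strongly self-absorbing Kirchberg algebras for arbitrary countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conjugacy classes of $G$-kernels of a strongly self-absorbing Kirchberg algebra in the bootstrap category form a semigroup, which Izumi described by an exact sequence for $\Z^n$ and for poly-$\Z$ groups of Hirsch length at most 5.
For every countable group $G$, we show that this semigroup has a smallest ideal, that the ideal is a group, and that Izumi's sequence is exact for it and splits naturally.
The ideal is the whole semigroup if and only if $G$ is amenable and torsion-free.
For exact groups, we classify up to conjugacy the amenable $G$-kernels having the Rokhlin property on finite subgroups.
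\end{abstract}

\section{Introduction}

An injective homomorphism $\alpha$ from a countable group $G$ to the outer automorphism group of an operator algebra with trivial center is called a $G$-kernel. Its basic invariant is the obstruction class $\ob(\alpha)\in H^3(G,\T)$.
For the hyperfinite II$_1$ factor and amenable $G$, this class determines $\alpha$ up to conjugacy by Connes \cite{C}, Jones \cite{J}, and Ocneanu \cite{O}, whether or not $G$ has torsion.
For C$^*$-algebras K-theory intervenes, as was first observed by Evington and Gir\'on Pacheco \cite{EGP}.

Let $A$ be a strongly self-absorbing Kirchberg algebra in the bootstrap category, and let $\cF_A(G)$ be the semigroup of conjugacy classes of $G$-kernels of $A$ under tensor product.
Izumi \cite{I} introduced a refinement $\tob$ of the obstruction class. For amenable $G$ with a finite model of $BG$, he conjectured that $\cF_A(G)$ is a group and that
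\begin{equation}\label{seq}
0\longrightarrow\ker\delta_1\longrightarrow\cF_A(G)\xrightarrow{\ \tob\ }H^3(G,K_0^\#(A))\longrightarrow0
\end{equation}
is exact \cite[Conjecture 4.10]{I}. Here $\delta_1$ is the primary obstruction map on the Dadarlat--Pennig group $\bE^1_A(BG)$.
His main theorem \cite[Theorem 4.15]{I} establishes this for $\Z^n$ and for poly-$\Z$ groups of Hirsch length at most 5.
He also pointed out that $\cF_{\cO_2}(G)$ is not a group for finite non-trivial $G$, and he raised the problems of splitting the sequence naturally and of treating non-amenable groups.

Since then, Gir\'on Pacheco, Izumi, and Pennig \cite{GIP} have interpreted the invariants by means of crossed modules. Pennig and Tridimas \cite{PT} have constructed infinite loop structures on the resulting classifying spaces, with a view to Izumi's conjectures.
For finite groups, $G$-kernels with the Rokhlin property have been classified by Gir\'on Pacheco \cite{GP} and by Gir\'on Pacheco and Szab\'o \cite{GPS}. Kitamura \cite{Kit} has determined the range of $\tob$ for finite cyclic groups and the Cuntz algebras.

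The purpose of this paper is to extend Izumi's theorem to all countable groups.
We construct a natural invariant $\rho(\alpha)\in\ker\delta_1$ and an idempotent $\varepsilon\in\cF_A(G)$. We prove that $\cF^0_A(G)=\cF_A(G)+\varepsilon$ is both the smallest ideal and the Grothendieck group of $\cF_A(G)$, and that
$$(\rho,\tob):\cF_A^0(G)\longrightarrow\ker\delta_1\oplus H^3(G,K_0^\#(A))$$
is an isomorphism (Theorem \ref{main}).
There is no assumption on torsion, amenability, exactness, or the size of $BG$.
Thus two $G$-kernels have the same invariants exactly when they become conjugate after tensoring with a third one. For finite groups, $\ob$ alone decides this (Corollary \ref{finite}).

We then ask which $G$-kernels lie in the ideal, and are therefore classified up to conjugacy.
For exact $G$, this is the case for every amenable $G$-kernel having the Rokhlin property on finite subgroups (Theorem \ref{Rokhlin}).
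Moreover, $\cF^0_A(G)=\cF_A(G)$ if and only if $G$ is amenable and torsion-free (Theorem \ref{sharp}). This includes Izumi's conjecture, and shows that for every other group the passage to the ideal is unavoidable.

Our method is to make the obstruction class vanish on the quotient of a free $G$-space that is acyclic with coefficients in $K_0(A)$. Such a space serves both to define $\rho$ and to construct $G$-kernels.
We also use Meyer's idea \cite{Me21} of twisting a proper algebra by a bundle. He twists the Higson--Kasparov algebra, which is $KK^G$-equivalent to $\C$. Our algebra is in general only non-equivariantly equivalent to $\C$, but it exists for every group.
The main analytic input is the theorem of Gabe and Szab\'o \cite{GS}, which we apply to genuine actions only.

\section{Preliminaries}

Throughout, $G$ is a countable discrete group, possibly finite. The algebra $A$ is either $\cO_2$ or $M_{\fP^\infty}\otimes\cO_\infty$ for a possibly empty set $\fP$ of primes.
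We put $A^s=A\otimes\K$ and $R=K_0(A)$, so that $R$ is $0$ or $\Z[1/p;\,p\in\fP]$.
A $G$-algebra is a separable C$^*$-algebra with a $G$-action, and $A$ carries the trivial action unless another one is specified.
Tensor products are minimal. We write $\sim$ for $KK^G$-equivalence, and compose morphisms in $KK^G$ from right to left.
An ideal of a commutative semigroup $S$ is a non-empty subset $I$ with $I+S\subset I$.

For $\omega\in Z^3(G,\T)$, an $\omega$-anomalous action $(\beta,u)$ on a C$^*$-algebra $B$ consists of $\beta_g\in\Aut(B)$ and $u(g,h)\in U(M(B))$ with
\begin{gather*}
\beta_g\circ\beta_h=\Ad u(g,h)\circ\beta_{gh},\\
\beta_g(u(h,k))u(g,hk)=\omega(g,h,k)u(g,h)u(gh,k).
\end{gather*}
It is a cocycle action if $\omega=1$.
Every $G$-kernel $\alpha$ of $A$ lifts to an anomalous action, and $\ob(\alpha)=[\omega]$.

We recall the invariants of \cite[Section 3]{I}.
The group $K_0^\#(A)$ of homotopy classes of paths in $U(A)$ from $1$ to a scalar fits into an exact sequence
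\begin{equation}\label{coeff}
0\longrightarrow R\xrightarrow{\ j\ }K_0^\#(A)\xrightarrow{\ \ev\ }\T\longrightarrow0.
\end{equation}
If $R\neq0$, then $K_0^\#(A)\cong R/\Z\times\R$ with $\ev([x],y)=e^{2\pi i(y-x)}$.
Replacing each $u(g,h)$ in the formula for $\omega$ by a path from $1$ to $u(g,h)$ gives a class $\tob(\alpha)\in H^3(G,K_0^\#(A))$. For a cocycle action it gives a class $\kappa^3(\alpha,u)\in H^3(G,R)$.

Let $\cE_A(G)$ be the semigroup of cocycle conjugacy classes of outer cocycle actions on $A$, and let $f:\cE_A(G)\to\cF_A(G)$ be the forgetful map.
The invariants are additive, and
\begin{equation}\label{rel}
\ev_*\circ\tob=\ob,\qquad \tob\circ f=j_*\circ\kappa^3,\qquad
\kappa^3(\alpha,\mu u)=\kappa^3(\alpha,u)+\partial_A[\mu],
\end{equation}
where $\mu\in Z^2(G,\T)$ and $\partial_A$ is the connecting map of Eq.(\ref{coeff}).

After tensoring with $\id_\K$, any cocycle action is equivalent to a genuine action, which we call its stabilization.
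Stabilization identifies $\cE_A(G)$ with the set of outer actions on $A^s$ that are trivial on $K_0$, modulo cocycle conjugacies that are trivial on $K_0$. This is \cite[Lemma 4.1]{I}, whose proof applies to every countable group.
In this way we regard elements of $\cE_A(G)$ as $G$-algebras.

For a CW-complex $Z$, the locally trivial $A^s$-bundles over $Z$ form an abelian group $E^1_A(Z)=[Z,B\Aut(A^s)]$ under tensor product \cite{DP1}.
Those with trivial monodromy on $K_0$ form the subgroup $\bE^1_A(Z)=[Z,B\Aut_0(A^s)]$.
The group $\pi_i(\Aut_0(A^s))$ is $R$ for even $i\geq2$ and $0$ otherwise, and $\Aut(A)$ is contractible.
Let $\delta_1:\bE_A^1(Z)\to H^3(Z,R)$ be the primary obstruction. When no space is mentioned, $\ker\delta_1$ refers to $Z=BG$.

For $x\in\cE_A(G)$, let $b(x)\in\bE^1_A(BG)$ be the class of the bundle $EG\times_GA^s$ associated with $x$.
It vanishes if $x$ is the class of a genuine action on $A$. By \cite[Theorem 4.2]{I},
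\begin{equation}\label{primary}
\delta_1\circ b=\kappa^3.
\end{equation}
The proof there does not need outerness, but it is written for infinite torsion-free groups.
The general case follows by naturality. Indeed, the Kan--Thurston theorem in the form \cite[Theorem A]{L}, applied to the 4-skeleton of $BG$, gives a countable finite dimensional aspherical complex mapping to that skeleton by a homology equivalence. Its fundamental group $\Gamma$ is torsion-free, and $H^3(G,R)\to H^3(\Gamma\times\Z,R)$ is injective.

We use the following results. Amenability of actions is understood as in \cite{OS}. It holds for proper algebras, and it passes to tensor products with arbitrary actions.

\begin{theorem}\label{known}
\begin{itemize}
\item[$(1)$] {\rm(\cite[Theorem 2.1]{Me21}, \cite[Theorem 6.1]{OS}, \cite[Theorem 3.13]{GS})}
Every nuclear $G$-algebra $B$ is $KK^G$-equivalent to a stable Kirchberg algebra with an outer action. The action can be chosen amenable if that on $B$ is.
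If moreover $B$ is unital, there is a unital equivariant embedding, invertible in $KK^G$, of $B$ into a unital Kirchberg algebra with an amenable outer action.
\item[$(2)$] {\rm(\cite[Theorems 3.15, 5.8, 6.2]{GS})}
A $KK^G$-equivalence between amenable outer actions on stable Kirchberg algebras lifts to a cocycle conjugacy.
For exact $G$ and amenable outer actions on unital Kirchberg algebras, two unital equivariant embeddings with the same $KK^G$-class are asymptotically unitarily equivalent via asymptotically invariant unitaries.
\item[$(3)$] {\rm(\cite{Kir}, \cite{Ga})}
Two separable, nuclear, stable, $\cO_\infty$-absorbing C$^*$-algebras with the same Hausdorff primitive ideal space $Z$ are $C_0(Z)$-linearly isomorphic if they are $C_0(Z)$-linearly $KK$-equivalent.
\item[$(4)$] {\rm(\cite[Theorem 8.5]{MN}, based on \cite{Tu})}
Let $X$ be an amenable compact metrizable $G$-space. If a morphism $y$ in $KK^G$ is invertible in $KK^H$ for every finite subgroup $H$, then $y\otimes\id_{C(X)}$ is invertible in $KK^G$.
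\item[$(5)$] {\rm(\cite[Theorem 2.6]{Sz})}
Let $B$ and $D$ be unital $G$-algebras. Assume that $D$ has approximately $G$-inner half-flip, that is, the two embeddings $D\to D\otimes D$ are approximately unitarily equivalent via approximately invariant unitaries.
If $D$ maps unitally and equivariantly to the central sequence algebra of $B$, then $B$ is cocycle conjugate to $B\otimes D$.
\end{itemize}
\end{theorem}

\section{A secondary invariant}

In this section we assume $R\neq0$. For $A=\cO_2$ we have $\bE^1_A=0$, and we simply put $\rho=0$.

\subsection{A splitting of $\delta_1$}
We say that a space is $R$-acyclic if it has the $R$-homology of a point.
An example is $K(R/\Z,2)$, whose reduced integral homology is $\fP$-primary torsion.

\begin{lemma}\label{local}
\begin{itemize}
\item[$(1)$] A map of CW-complexes inducing an isomorphism of $H_*(\cdot,R)$ induces an isomorphism of $\bE^1_A$.
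Every map from an $R$-acyclic CW-complex to $\Aut_0(A^s)$ is null-homotopic.
\item[$(2)$] There is a natural homomorphism $\sigma:H^3(Z,R)\to\bE_A^1(Z)$ with $\delta_1\circ\sigma=\id$. Its image contains $[A\otimes\cK]$ for every $\K$-bundle $\cK$ over $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The spaces $B\Aut_0(A^s)$ and $\Aut_0(A^s)$ are connected and simple, and their homotopy groups are $R$ or $0$. Thus all the obstruction groups vanish.

(2) Tensoring with $A$ gives an H-map $K(\Z,3)=B\Aut(\K)\to B\Aut_0(A^s)$, which is the inclusion $\Z\to R$ on $\pi_3$.
The map $K(\Z,3)\to K(R,3)$ has $R$-acyclic homotopy fiber. By (1), our H-map therefore extends to $\sigma:K(R,3)\to B\Aut_0(A^s)$, and $\sigma$ is the identity on $\pi_3$.
Applying (1) to $K(\Z,3)^2\to K(R,3)^2$, we see that $\sigma$ is an H-map.
\end{proof}

We denote by $\Pi=\id-\sigma\circ\delta_1$ the resulting projection onto $\ker\delta_1$.

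\subsection{Anomalous actions on $\K$-bundles}
By a principal $G$-space we mean the total space $Y$ of a principal $G$-bundle over a countable locally finite simplicial complex.
We choose $EG$ to be of this form. Products of principal $G$-spaces are again principal $G$-spaces.
We write $\Gamma_0$ for the algebra of sections vanishing at infinity.

\begin{definition}
An $\omega$-gerbe is a locally trivial $\K$-bundle $\cK$ over an $R$-acyclic principal $G$-space $Y$, together with an $\omega$-anomalous action on $\Gamma_0(\cK)$ inducing the given action on $Y$.
\end{definition}

The exterior tensor product $\cK\boxtimes\cK'$ of an $\omega$-gerbe and an $\omega'$-gerbe is an $\omega\omega'$-gerbe.
For earlier constructions of anomalous actions on continuous trace algebras, see \cite{CJ}.

\begin{lemma}\label{gerbe}
If $[\omega]\in\ev_*H^3(G,K_0^\#(A))$, there exists an $\omega$-gerbe.
\end{lemma}

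\begin{proof}
By the description of $K_0^\#(A)$, the image of $[\omega]$ in $H^4(G,\Z)$ is the Bockstein of a class in $H^3(G,R/\Z)$.
Let $Z$ be the homotopy fiber of the corresponding map $BG\to K(R/\Z,3)$.
Its homotopy groups are countable, so we may take $Z$ to be a countable locally finite simplicial complex.
The pull-back $Y$ of $EG$ to $Z$ is a $K(R/\Z,2)$, and hence is $R$-acyclic. By construction, the image of $[\omega]$ in $H^4(Z,\Z)$ vanishes.

Let $\{V_a\}$ be the cover of $Y$ by the open stars of the vertices. Let $\check C^q$ be the group of normalized \v Cech $q$-cochains of this cover with values in continuous $\T$-valued functions.
Since $G$ acts freely on the vertices, $\check C^q$ is a coinduced $G$-module.
Therefore the double complex $C^p(G,\check C^q)$ has the same cohomology as $(\check C^*)^G$. The latter is the \v Cech complex of the star cover of $Z$, whose third cohomology is $H^4(Z,\Z)$.
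Under this identification, $\omega\in C^3(G,\check C^0)$ represents the image of $[\omega]$, so it is a total coboundary.

We thus obtain $u\in C^2(G,\check C^0)$, $v\in C^1(G,\check C^1)$, and a \v Cech cocycle $\tau\in\check C^2$. After inverting $v$ and $\tau$ if necessary, they satisfy
\begin{align*}
(g\cdot u_{h,k})\,u_{g,hk}&=\omega(g,h,k)\,u_{g,h}\,u_{gh,k},\\
v_g(a,b)\,(g\cdot v_h)(a,b)&=u_{g,h}(a)\,v_{gh}(a,b)\,u_{g,h}(b)^{-1},\\
v_g(a,c)\,(g\cdot\tau)(a,b,c)&=v_g(a,b)\,v_g(b,c)\,\tau(a,b,c).
\end{align*}
The Raeburn--Taylor algebra \cite{RT} of $\tau$ is the completion of the algebra of finite matrices $F(a,b)\in C_c(V_a\cap V_b)$ with the product
$$(FF')(a,c)=\sum_bF(a,b)F'(b,c)\tau(a,b,c).$$
It has continuous trace and spectrum $Y$, so its tensor product with $\K$ is $\Gamma_0(\cK)$ for a locally trivial $\K$-bundle $\cK$.
By the third equation, $\beta_g(F)(a,b)=v_g(a,b)(g\cdot F)(a,b)$ defines an automorphism.
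Regard $u_{g,h}$ as a diagonal unitary multiplier. Then the first two equations say that $(\beta,u)$ is an $\omega$-anomalous action.
\end{proof}

\subsection{Invariant $\rho(\alpha)$ for a $G$-kernel $\alpha$}
Let $(\alpha,u)$ be an $\omega$-anomalous action on $A$, not necessarily outer.
By Eq.(\ref{rel}) and Lemma \ref{gerbe}, there is an $\omega^{-1}$-gerbe $\cK$, say over $Y$.
Then $A\otimes\Gamma_0(\cK)$ carries a cocycle action. Its stabilization is a $G$-equivariant $A^s$-bundle over $Y$, which descends to $Y/G$.
The section algebra of the descended bundle is $C_0(Y/G)$-linearly stably isomorphic to the crossed product. Hence the bundle depends only on the equivalence class of the cocycle action.

The monodromy of this bundle preserves the class of $1_A\otimes q$ for a rank one projection $q$, so the bundle belongs to $\bE^1_A(Y/G)$.
The classifying map $Y/G\to BG$ has $R$-acyclic homotopy fiber. Thus Lemma \ref{local} identifies the bundle with an element
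$$\langle\alpha,\cK\rangle\in\bE^1_A(BG).$$
By construction,
\begin{equation}\label{add}
\langle\alpha\otimes\alpha',\cK\boxtimes\cK'\rangle=\langle\alpha,\cK\rangle+\langle\alpha',\cK'\rangle.
\end{equation}

\begin{definition}
For a homomorphism $\alpha:G\to\Out(A)$, we choose a lifting and a gerbe as above, and put $\rho(\alpha)=\Pi\langle\alpha,\cK\rangle\in\ker\delta_1$.
\end{definition}

\begin{proposition}\label{rho}
The class $\rho(\alpha)$ depends only on the conjugacy class of $\alpha$. It is additive under tensor product and natural in $G$, and $\rho\circ f=\Pi\circ b$.
\end{proposition}

\begin{proof}
Let $\cK$ and $\cK'$ be $\omega^{-1}$-gerbes, and choose an $\omega$-gerbe $\cK''$. By Eq.(\ref{add}),
$$\langle\alpha,\cK\rangle+\langle\id_A,\cK'\boxtimes\cK''\rangle=\langle\alpha,\cK'\rangle+\langle\id_A,\cK\boxtimes\cK''\rangle.$$
The second term on each side comes from a $\K$-bundle, so $\Pi$ annihilates it by Lemma \ref{local}. Hence the choice of the gerbe is irrelevant.

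Another lifting differs from $(\alpha,u)$ by an inner perturbation and a scalar 2-cochain $\mu$. The perturbation gives an equivalent cocycle action. The cochain is compensated by multiplying the unitaries of $\cK$ by $\mu^{-1}$.
Conjugacy invariance is clear, and additivity follows from Eq.(\ref{add}).
For naturality with respect to a homomorphism $G'\to G$, pull $\cK$ back to the principal $G'$-space $Y\times EG'$.
For a cocycle action, the gerbe $EG\times\K$ gives the last formula.
\end{proof}

\section{The smallest ideal}

We now allow $A=\cO_2$ again.

\subsection{Algebras over principal $G$-spaces}
A $G$-algebra over a principal $G$-space $Y$ is a $G$-algebra $Q$ with a non-degenerate equivariant homomorphism from $C_0(Y)$ to the center of $M(Q)$.
For a bundle $\cB$ of nuclear C$^*$-algebras over $Y$, we denote by $Q\otimes_Y\cB$ the balanced tensor product of $Q$ and $\Gamma_0(\cB)$ over $C_0(Y)$.

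The next construction is in the spirit of Kasparov and Skandalis \cite{KS}. Here $K_*(Y)$ is K-homology with compact supports.

\begin{lemma}\label{PY}
For every principal $G$-space $Y$, there is a nuclear $G$-algebra $P_Y$ over $Y$ that lies in the bootstrap category and satisfies $K_*(P_Y)\cong K_*(Y)$ as $G$-modules.
If $Y$ is $R$-acyclic, then $P_Y\otimes A$ is $KK$-equivalent to $A$, and $G$ acts trivially on its K-theory.
\end{lemma}

\begin{proof}
Label the vertices of $Z=Y/G$ by distinct positive integers. Let $Z_n\subset\R^{2n}$ be the full subcomplex on the labels at most $2n$, realized by barycentric coordinates.
For $x\in\R^{2n}$, let $x_+$ be its positive part, and put
$$W_n=\{x\in\R^{2n};\ x_+\neq0\text{ and }\{i;\,x_i\geq0\}\text{ is a simplex of }Z\}.$$
This set is open, and $r_n(x)=x_+/\|x_+\|_1$ maps it to $Z_n$.
The preimage of the open star of a simplex $s$ is star-shaped about the vector that is $1$ on $s$ and $-1$ elsewhere. Hence $r_n$ is a homotopy equivalence.
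With $J=(-\infty,0)^2$, we have $W_n\times J\subset W_{n+1}$ and $r_{n+1}(x,t)=r_n(x)$.
Let $\tilde W_n$ be the pull-back of the covering $Y\to Z$ by $r_n$. It has a $G$-invariant complex structure coming from $\R^{2n}=\C^n$, and a $G$-map to $Y$.

Put $S=C_0(\R^2)\otimes\K$.
The unitary $S^3=SU(2)\subset M_2$ defines a homomorphism $C_0(\R)\to C_0(\R^3)\otimes M_2$ that is an isomorphism on K-theory.
Suspending and stabilizing it, and reflecting $J$ if necessary, we get a homomorphism $S\to C_0(J)\otimes S$ representing the Bott element.
Let $P_Y$ be the inductive limit of
$$C_0(\tilde W_n)\otimes S\longrightarrow C_0(\tilde W_n\times J)\otimes S\subset C_0(\tilde W_{n+1})\otimes S.$$
These maps are equivariant and $C_0(Y)$-linear, so $P_Y$ is a $G$-algebra over $Y$.
Poincar\'e duality $K_*(C_0(\tilde W_n))\cong K_*(\tilde W_n)$ is compatible with open embeddings preserving the complex structure and with the Bott map. Therefore
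$$K_*(P_Y)\cong\varinjlim K_*(\tilde W_n)\cong K_*(Y)$$
equivariantly.

If $Y$ is $R$-acyclic, the map from $Y$ to a point is an isomorphism on $K_*(\cdot)\otimes R$ by the Atiyah--Hirzebruch spectral sequence. The K\"unneth theorem and the UCT give the last statement.
\end{proof}

Let $\cS$ be the class of nuclear $G$-algebras that are non-equivariantly $KK$-equivalent to $A$. We extend $b$ to $\cS$.
For a $G$-algebra $B$, put $B_{BG}=\Gamma_0(EG\times_GB)$.
A $KK^G$-equivalence $B\sim B'$ induces a $C_0(BG)$-linear $KK$-equivalence between $B_{BG}$ and $B'_{BG}$ \cite[Section 3]{Ka}.
By Theorem \ref{known},(1) and the Kirchberg--Phillips theorem, each $B\in\cS$ is $KK^G$-equivalent to an action on $A^s$.
Thus $B_{BG}$ is $C_0(BG)$-linearly $KK$-equivalent to the section algebra of an $A^s$-bundle.
Such section algebras absorb $A^s$, so the bundle is unique by Theorem \ref{known},(3).
We denote its class by $b(B)\in E^1_A(BG)$. It is invariant under $\sim$, and $b(B\otimes B')=b(B)+b(B')$.

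The following lemma adapts arguments of \cite[Section 3]{Me21}.

\begin{lemma}\label{twist}
\begin{itemize}
\item[$(1)$] If $B\in\cS$ and $b(B)=0$, then $Q\otimes B\sim Q\otimes A$ for every $G$-algebra $Q$ over $EG$.
\item[$(2)$] Every element of $E^1_A(BG)$ is $b(Q)$ for some $Q\in\cS$ over $EG$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) We may assume that $B$ is $A^s$ with an action whose bundle is trivial. Then $C_0(EG,B)$ and $C_0(EG,A^s)$ are isomorphic $G$-algebras over $EG$, where $A^s$ has the trivial action. Now take the balanced tensor product with $Q$.

(2) Let $Q_0=P_{EG}\otimes A\in\cS$. Given an $A^s$-bundle $\cB$ over $BG$, let $\tilde\cB$ be its pull-back to $EG$, and put $Q=Q_0\otimes_{EG}\tilde\cB$.
Since $\tilde\cB$ is non-equivariantly trivial, $Q\in\cS$.

The two projections $EG\times EG\to EG$ are $G$-homotopic, so the two pull-backs of $\tilde\cB$ are equivariantly isomorphic.
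Tensoring them with $C_0(EG)\otimes Q_0$ over $EG\times EG$, we get
$$C_0(EG)\otimes Q\cong\Gamma_0(\tilde\cB)\otimes Q_0$$
as $G$-algebras over the first factor $EG$.
It follows that $Q_{BG}\cong(Q_0)_{BG}\otimes_{BG}\cB$, and hence $b(Q)=b(Q_0)+[\cB]$.
As $E^1_A(BG)$ is a group, this proves (2).
\end{proof}

\subsection{Group $\cE^0_A(G)$}

\begin{definition}
Let $\cE^0_A(G)$ be the set of $x\in\cE_A(G)$ such that $x$ is amenable and $x\sim Q\otimes A$ for some $G$-algebra $Q$ over $EG$.
\end{definition}

\begin{theorem}\label{cocycle}
The set $\cE^0_A(G)$ is an ideal of $\cE_A(G)$, and $b$ maps it isomorphically onto $\bE^1_A(BG)$.
\end{theorem}

\begin{proof}
Both defining conditions are preserved by tensoring with an arbitrary action.

Let $c\in\bE^1_A(BG)$, and choose $Q$ with $b(Q)=c$ by Lemma \ref{twist},(2).
The action on $Q\otimes A$ is proper, so it is $KK^G$-equivalent to an amenable outer action on $A^s$.
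This action is trivial on $K_0$, since its bundle is $c$. It therefore defines $x\in\cE^0_A(G)$ with $b(x)=c$.

Let $x,y\in\cE^0_A(G)$ satisfy $b(x)=b(y)$, and choose $z$ with $b(z)=-b(x)$.
Lemma \ref{twist},(1) gives
$$x\sim x\otimes A\sim x\otimes z\otimes y\sim A\otimes y\sim y.$$
Since $x\sim x\otimes A$, the units of $R=KK(A,A)$ act on $x$ by $KK^G$-automorphisms, and they induce all automorphisms of $K_0(A^s)$.
We may thus assume that the equivalence $x\sim y$ is trivial on $K_0$. Then $x=y$ by Theorem \ref{known},(2).
\end{proof}

We denote by $\be$ the unit of the group $\cE^0_A(G)$, and put
$$\varepsilon=f(\be),\qquad\cF^0_A(G)=\cF_A(G)+\varepsilon.$$
Since $\varepsilon$ is idempotent, $\rho(\varepsilon)=0$ and $\tob(\varepsilon)=0$.

\subsection{Structure of $\cF^0_A(G)$}
We can now state the main theorem.

\begin{theorem}\label{main}
Let $A$ be a strongly self-absorbing Kirchberg algebra in the bootstrap category, and let $G$ be any countable discrete group.
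\begin{itemize}
\item[$(1)$] $\cF^0_A(G)$ is a group with unit $\varepsilon$, and it is the smallest ideal of $\cF_A(G)$. The map $[\alpha]\mapsto[\alpha]+\varepsilon$ identifies it with the Grothendieck group of $\cF_A(G)$.
\item[$(2)$] The map
$$(\rho,\tob):\cF^0_A(G)\longrightarrow\ker\delta_1\oplus H^3(G,K_0^\#(A))$$
is an isomorphism. In particular, identifying $\bE^1_A(BG)$ with $\cE^0_A(G)$, we have an exact sequence
$$0\longrightarrow\ker\delta_1\xrightarrow{\ f\ }\cF^0_A(G)\xrightarrow{\ \tob\ }H^3(G,K_0^\#(A))\longrightarrow0,$$
and $\rho$ splits it naturally in $G$.
\end{itemize}
\end{theorem}

Here a homomorphism $G'\to G$ acts on $\cF^0_A$ by composition, followed by tensoring with the idempotent $\varepsilon$ of $G'$.
Before the proof, we construct $G$-kernels with a prescribed obstruction class.

\begin{lemma}\label{realize}
Every class $[\omega]\in\ev_*H^3(G,K_0^\#(A))$ is the obstruction of a $G$-kernel of $A$.
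\end{lemma}

\begin{proof}
For $\cO_2$ this is \cite[Theorem 2.4]{I}, so assume $R\neq0$.
Choose an $\omega$-gerbe $\cK$ over $Y$. Then $B=P_Y\otimes_Y(A\otimes\cK)$ is nuclear and carries an $\omega$-anomalous action $(\beta,u)$.
By Lemma \ref{local}, the bundle $A\otimes\cK$ is trivial as an $\Aut_0(A^s)$-bundle. Hence $B\cong P_Y\otimes A^s$, which is $KK$-equivalent to $A$.
In this trivialization, $\beta_g$ is the action of $g$ on $P_Y$ composed with the automorphism given by a continuous map $Y\to\Aut_0(A^s)$.
That map is null-homotopic by Lemma \ref{local}, so $\beta_g$ is trivial on $K_0(B)$ by Lemma \ref{PY}.

We next replace $B$ by a Kirchberg algebra. This is a special case of a construction of Kitamura \cite{Kit}, and we give the formulas.
Choose a faithful non-degenerate representation of $B$ of infinite multiplicity on a separable Hilbert space $L$. Regard $E_0=L\otimes B$ as a $B$-correspondence whose left action is on $L$.
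Let $E$ be the completion of the finitely supported functions $G\to E_0$ with
$$(a\eta a')(s)=\beta_s(a)\eta(s)\beta_s(a'),\qquad
\langle\eta,\zeta\rangle=\sum_s\beta_s^{-1}(\langle\eta(s),\zeta(s)\rangle).$$
Put $(V_g\eta)(s)=u(s,g)\eta(sg)u(s,g)^*$. The scalars $\omega$ cancel, and we obtain
\begin{gather*}
V_g(a\eta a')=\beta_g(a)V_g(\eta)\beta_g(a'),\qquad\langle V_g\eta,V_g\zeta\rangle=\beta_g(\langle\eta,\zeta\rangle),\\
V_gV_h\eta=u(g,h)V_{gh}(\eta)u(g,h)^*.
\end{gather*}
Thus $(\beta,u)$ extends to the Toeplitz--Pimsner algebra $\mathcal T_E$, which contains $B$ non-degenerately.

The correspondence $E$ is again of the form $L'\otimes B$, for a faithful representation on $L'$ containing no non-zero compact operator.
Hence $\mathcal T_E$ is a Kirchberg algebra and $B\subset\mathcal T_E$ is a $KK$-equivalence (\cite[Theorem 2.8]{Ku} and \cite[Theorem 4.4]{Pi}; see the proof of \cite[Theorem 2.1]{Me21}).
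We obtain an $\omega$-anomalous action on $\mathcal T_E\otimes\K\cong A^s$ that is trivial on $K_0$.
As in the proof of \cite[Lemma 4.1]{I}, an inner perturbation of it fixes $1\otimes\K$, and so comes from an $\omega$-anomalous action on $A$.
Tensoring with an outer action on $\cO_\infty$ makes the resulting homomorphism to $\Out(A)$ injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Clearly $\cF^0_A(G)$ is an ideal with unit $\varepsilon$.
As observed in the proof of \cite[Theorem 4.13]{I}, the opposite $G$-kernel on $A^{\mathrm{op}}\cong A$ satisfies $[\alpha]+[\alpha^{\mathrm{op}}]=f(x)$ for some $x\in\cE_A(G)$.
By Theorem \ref{cocycle}, there is $y\in\cE^0_A(G)$ with $x+y=\be$. Then $[\alpha^{\mathrm{op}}]+f(y)$ is an inverse of $[\alpha]+\varepsilon$, so $\cF^0_A(G)$ is a group.
An ideal containing $[\alpha]$ contains $[\alpha]+\varepsilon+\cF^0_A(G)=\cF^0_A(G)$.
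Finally, every homomorphism from $\cF_A(G)$ to a group annihilates $\varepsilon$, and so factors uniquely through $[\alpha]\mapsto[\alpha]+\varepsilon$.

(2) Assume that $[\alpha]\in\cF^0_A(G)$ has trivial invariants.
Since $\ob(\alpha)=0$, we have $[\alpha]=f(x)$ for some $x$, and $j_*\kappa^3(x)=0$.
Thus $\kappa^3(x)$ is in the image of $\partial_A$. By Eq.(\ref{rel}), we can arrange $\kappa^3(x)=0$ by multiplying the unitaries by a scalar cocycle.
Replacing $x$ by $x+\be$, we may also assume $x\in\cE^0_A(G)$.
Now Eq.(\ref{primary}) and Proposition \ref{rho} give $b(x)=\Pi b(x)=\rho(\alpha)=0$. Hence $x=\be$ and $[\alpha]=\varepsilon$.

By Theorem \ref{cocycle} and Lemma \ref{local}, the pair $(\Pi\circ b,\kappa^3)$ maps $\cE^0_A(G)$ onto $\ker\delta_1\oplus H^3(G,R)$.
Therefore the image of $(\rho,\tob)$ contains
$$\ker\delta_1\oplus j_*H^3(G,R)=\ker\delta_1\oplus\ker\ev_*.$$
By Lemma \ref{realize}, the image also maps onto the quotient by this subgroup, which is $\ev_*H^3(G,K_0^\#(A))$. This proves surjectivity.
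The exact sequence follows, since $(\rho,\tob)(f(c))=(c,0)$ for $c\in\ker\delta_1$.
\end{proof}

We say that $G$-kernels $\alpha$ and $\beta$ of $A$ are \textit{stably conjugate} if $\alpha\otimes\gamma$ and $\beta\otimes\gamma$ are conjugate for some $G$-kernel $\gamma$ of $A$.
The theorem says that $(\rho,\tob)$ is a complete invariant for this relation, and that $[\gamma]=\varepsilon$ always suffices.
For finite groups the result resembles Jones' theorem.

\begin{cor}\label{finite}
Let $G$ be finite. Two $G$-kernels of $A$ are stably conjugate if and only if they have the same obstruction class.
For $A=M_{\fP^\infty}\otimes\cO_\infty$, the map $\ob$ identifies $\cF^0_A(G)$ with the $\fP$-primary part of $H^3(G,\T)$.
\end{cor}

\begin{proof}
For $\cO_2$ there is nothing to prove.
Otherwise $H^3(G,K_0^\#(A))=H^3(G,R/\Z)$ is the $\fP$-primary part of $H^3(G,\mathbb Q/\Z)=H^3(G,\T)$. It remains to show $\ker\delta_1=0$.

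For $A=\cO_\infty$, the 3-connected cover of $B\Aut_0(A^s)$ is $BBSU_\otimes$ by \cite{DP2}. In general it is the localization of this space away from $\fP$, as tensoring with $A$ induces $\Z\to R$ on the non-zero homotopy groups.
The spectrum $\Sigma^\infty BG$ is a finite wedge of $p$-torsion spectra, and $bsu_\otimes$ is equivalent to $\Sigma^4ku$ after localization at any prime \cite{AP}.
Hence $\ker\delta_1$ is a quotient of a direct summand of $ku^5(BG)$.

The maps $ku^0\to H^0$ and $ku^2\to H^2$ are surjective for every CW-complex, being given by the rank and the first Chern class.
The Bott exact sequence thus gives injections $ku^5(BG)\to ku^3(BG)\to ku^1(BG)=K^1(BG)$. The last group vanishes by \cite{AS}.
\end{proof}

\section{$G$-kernels in the smallest ideal}

\subsection{Amenability and the Rokhlin property}
For a C$^*$-algebra $B$, let $B^\infty=\ell^\infty(\N,B)/c_0(\N,B)$, and put $A_\infty=A^\infty\cap A'$.
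A $G$-kernel $\alpha$ induces a genuine action on $A_\infty$, which we also denote by $\alpha$.
We use two standard reindexing facts about unital equivariant homomorphisms, or completely positive maps, defined on separable algebras.
A map into $A_\infty$ can be reindexed so that its range commutes with a given separable subset. A map into $(A_\infty)^\infty$ gives rise to a map into $A_\infty$.

\begin{definition}
A $G$-kernel $\alpha$ is \textit{amenable} if there are finitely supported functions $\xi_n:G\to A_\infty$ such that, for all $s\in G$,
\begin{equation}\label{QAP}
\sum_g\xi_n(g)^*\xi_n(g)=1,\qquad\lim_n\Big\|\sum_g|\alpha_s(\xi_n(g))-\xi_n(sg)|^2\Big\|=0.
\end{equation}
It is \textit{locally Rokhlin} if every finite subgroup $H$ admits a projection $q\in A_\infty$ with $\sum_{h\in H}\alpha_h(q)=1$.
\end{definition}

Up to reindexing, Eq.(\ref{QAP}) is the quasi-central approximation property of $A_\infty$, which is one of the equivalent forms of amenability in \cite{OS}. A definition by central sequences was suggested in \cite[Section 5]{I}.
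The first condition is automatic for amenable $G$, and the second for torsion-free $G$.

\begin{theorem}\label{Rokhlin}
Let $G$ be a countable exact group.
Amenable locally Rokhlin $G$-kernels of $A$ exist if and only if the order of every finite subgroup of $G$ is invertible in $R$.
In that case their conjugacy classes are precisely the elements of $\cF^0_A(G)$. In particular, they are classified up to conjugacy by $(\rho,\tob)$, and every value occurs.
\end{theorem}

The condition on the orders is necessary. Indeed, automorphisms of $A$ act trivially on $K_0(A)$, so a Rokhlin projection for $H$ shows that $[1]$ is divisible by $|H|$.
Until the end of the proof, we assume this condition and the exactness of $G$.
As in \cite[Proposition 4.12]{I}, the strategy is to embed a model action into $A_\infty$. We obtain the embedding from equivariant $KK$-theory instead of induction on the Hirsch length.

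Choose an amenable compact metrizable $G$-space $X_0$, and let $X$ be the space of probability measures on it.
Then $X$ is contractible. It is amenable, because approximately equivariant maps $X_0\to\mathrm{Prob}(G)$ extend affinely to $X$.
Let $\gamma$ be the quasi-free action on $\cO_\infty=C^*(S_{g,i};\,g\in G,\,i\in\N)$ given by $\gamma_s(S_{g,i})=S_{sg,i}$, and put
$$C=C(X)\otimes(\cO_\infty,\gamma).$$
For a finite subgroup $H$, let $M_H$ be the infinite tensor power of $(\K(\ell^2(H)),\Ad\lambda)$.

\begin{lemma}\label{embed}
Let $\alpha$ be amenable and locally Rokhlin. Then there are a unital $G$-equivariant homomorphism $C\to A_\infty$ and, for every finite subgroup $H$, a unital $H$-equivariant homomorphism $M_H\to A_\infty$.
\end{lemma}

\begin{proof}
Fix $x_0\in X_0$. The maps $F\mapsto\sum_gF(gx_0)\xi_n(g)^*\xi_n(g)$ are asymptotically equivariant, so they give an equivariant unital completely positive map $C(X_0)\to A_\infty$.
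By reindexing, we get such maps $\phi_1,\phi_2,\dots$ with mutually commuting ranges.
Their averages $\bar\phi_n=\frac1n\sum_{i\leq n}\phi_i$ satisfy
$$\|[\bar\phi_n(F),\bar\phi_n(F')]\|\leq\frac2n\|F\|\|F'\|.$$
Hence the range of $(\bar\phi_n)_n$ generates a commutative algebra $C(X')\subset(A_\infty)^\infty$.
An equivariant unital positive map $C(X_0)\to C(X')$ is the same as an equivariant continuous map $X'\to X$. We thus obtain $C(X)\to A_\infty$.

The embedding of $(\cO_\infty,\gamma)$ is obtained as in the proof of \cite[Proposition 4.12,(1)]{I}, and it needs only outerness.
Namely, the central sequence algebra along a free ultrafilter is purely infinite and simple, and each $\alpha_g$ with $g\neq e$ is outer on it.
Kishimoto's lemma \cite[Lemma 3.2]{Kis} and a diagonal argument give an isometry $S\in A_\infty$ with $S^*\alpha_g(S)=0$ for $g\neq e$.
We send $S_{g,i}$ to $\alpha_g(St_i)$, where the $t_i\in A_\infty$ are isometries with orthogonal ranges. Reindexing now gives $C\to A_\infty$.

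Let $q$ be a Rokhlin projection for $H$. As $|H|$ is invertible in $R$, there is a unital homomorphism $\phi:\K(\ell^2(H))\to A_\infty\cap\{q\}'$.
Then $m\mapsto\sum_h\alpha_h(q\phi(\lambda_h^*m\lambda_h))$ is a unital $H$-equivariant homomorphism. Commuting copies of it give $M_H\to A_\infty$.
\end{proof}

\subsection{Fixed points in sequence algebras}
From now on, $\xi_n:G\to C(X)$ denotes a fixed sequence satisfying Eq.(\ref{QAP}) for the action on $C(X)$.
For a $G$-algebra $B$, put
$$\Phi(B)=((B\otimes C)^\infty)^G.$$
The elements $(\sum_g\xi_n(g)\otimes S_{g,i})_n$ of $\Phi(\C)$, for $i\in\N$, are isometries with orthogonal ranges.
Thus every non-zero invariant projection of $B$ is properly infinite in $\Phi(B)$.

\begin{lemma}\label{functor}
The functor $B\mapsto K_0(\Phi(B))$ factors through $KK^G$.
\end{lemma}

\begin{proof}
By the universal property of $KK^G$ \cite[Theorem 6.6]{Me00}, we have to check split exactness, stability, and homotopy invariance.
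The first holds because $\Phi$ preserves equivariantly split extensions.
The third follows from the first two by Higson's theorem \cite[Theorem 3.2.2]{Hi}, applied to $B'\mapsto K_0(\Phi(B\otimes B'))$ for algebras $B'$ with trivial action.

For stability, let $0\neq L_0\subset L$ be separable $G$-Hilbert spaces. It suffices to show that the corner $\Phi(\K(L_0)\otimes B)$ of $\Phi(\K(L)\otimes B)$ is full.
By Fell absorption, there is an equivariant isometry $L\otimes\ell^2(G)\to L_0\otimes\ell^2(G\times\N)$. Consider the composition
$$L\otimes C\to L\otimes\ell^2(G)\otimes C\to L_0\otimes\ell^2(G\times\N)\otimes C\to L_0\otimes C.$$
Here the first map is induced by $c\mapsto\sum_g\delta_g\otimes\xi_n(g)c$, and the last by $\delta_{g,i}\otimes c\mapsto S_{g,i}c$.
Tensoring with $B$, we get module maps $V_n$ that preserve inner products and are asymptotically equivariant in norm.

The maps $V_n$ need not be adjointable. However, $V_nk$ is compact and $(V_nk)^*(V_nk)=k^*k$ for every compact operator $k$, as one checks on finite rank operators.
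For $k=(k_n)_n\in\Phi(\K(L)\otimes B)$, the element $y=(V_nk_n)_n$ is therefore $G$-invariant. It satisfies $y^*y=k^*k$, and $yy^*$ lies in the corner. Hence the corner is full.
\end{proof}

\subsection{A model action}
Let $\cL$ be the localizing subcategory of $KK^G$ generated by the algebras $C_0(G)\otimes B$.
It is closed under tensoring with any $G$-algebra.
By \cite[Theorem 7.3]{Me08}, it is complementary to the subcategory of non-equivariantly $KK$-contractible objects. This has two consequences.
A morphism in $\cL$ that is a non-equivariant $KK$-equivalence is invertible.
Moreover, there are $P\in\cL$ and $d\in KK^G(P,\C)$ such that $d$ is a non-equivariant $KK$-equivalence.

\begin{lemma}\label{inL}
Let $N$ be a $G$-algebra. Assume that for every finite subgroup $H$, it is $KK^H$-equivalent to the tensor product of $M_H$ and some $H$-algebra. Then $N\otimes C(X)\in\cL$.
\end{lemma}

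\begin{proof}
A transposition of two tensor factors of $M_H\otimes M_H$ is implemented by an invariant unitary. That unitary is connected to $1$ through invariant unitaries in these two factors.
Moving one factor at a time, we see that $M_H$ has approximately $H$-inner half-flip, and that $\id\otimes1:M_H\to M_H\otimes M_H$ is equivariantly homotopic to an isomorphism.
This map factors through $M_H\otimes C(H)$, so $M_H$ is a retract of $M_H\otimes C(H)$ in $KK^H$.

The morphism $d\otimes\id_{C(H)}$ is induced from a $KK$-equivalence, and so is invertible in $KK^H$. Hence the same holds for $d\otimes\id_{M_H}$ and for $d\otimes\id_N$.
By Theorem \ref{known},(4), we get $N\otimes C(X)\sim P\otimes N\otimes C(X)\in\cL$.
\end{proof}

Let $M$ be the tensor product, over all finite subgroups $H$, of the $G$-algebras $\bigotimes_{G/H}M_H$ obtained by tensor induction.
As an $H$-algebra, $M$ has $M_H$ as a tensor factor.
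Apply the unital case of Theorem \ref{known},(1) to $A\otimes M\otimes C(X)$. We get a unital Kirchberg algebra $D$ containing it, with an amenable outer action $\theta$. By Lemma \ref{inL}, $D\in\cL$.

By our assumption on the orders, the inclusion $\iota:A\to D$ is a non-equivariant $KK$-equivalence. In particular, $D\cong A$.
The morphism $\iota\circ(d\otimes\id_A):P\otimes A\to D$ lies in $\cL$, and hence is invertible. Thus there is $r\in KK^G(D,A)$ with
$$\iota\circ r=\id_D.$$

\begin{lemma}\label{model}
The action $\theta$ has approximately $G$-inner half-flip, and $[\theta]=\be$.
\end{lemma}

\begin{proof}
The two embeddings $A\to A\otimes A$ have the same $KK$-class. Hence the two embeddings $D\to D\otimes D$ agree in $KK^G$ after composition with $\iota$.
Composing further with $r$, we see that they agree. Theorem \ref{known},(2) gives the first statement.

Let $B'$ be a $G$-algebra that is non-equivariantly $KK$-equivalent to $A$, and consider
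$$KK^G_*(B,B')\longrightarrow KK_*^G(B\otimes\be,B'\otimes\be).$$
For $B=C_0(G)\otimes B_0$, Frobenius reciprocity identifies this map with $KK_*(B_0,A)\to KK_*(B_0\otimes A,A\otimes A)$. The latter is bijective, because $\id\otimes1:A\to A\otimes A$ is a $KK$-equivalence.
The map is therefore bijective for all $B\in\cL$.

In particular, tensoring with $\be$ is fully faithful on the two objects $D$ and $D\otimes\be$.
Their images are isomorphic since $\be\otimes\be\sim\be$, and so $D\sim D\otimes\be$.
This shows $[\theta]\in\cE^0_A(G)$. Since $\theta$ is a genuine action, $b([\theta])=0$, and hence $[\theta]=\be$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Rokhlin}]
The class of $\theta^{\otimes\infty}$ lies in the ideal $\cE^0_A(G)$ and has trivial bundle, so it is also $\be$.
Its central sequence algebra contains $D\supset M\otimes C(X)$ equivariantly.
Hence every element of $\cF_A(G)+\varepsilon$ is amenable and locally Rokhlin.

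Conversely, let $\alpha$ be amenable and locally Rokhlin.
By Lemma \ref{embed} and reindexing, we can choose an increasing sequence of separable unital $G$-invariant subalgebras of $A_\infty$ with the following property. The relative commutant of each one in the next contains a unital copy of $A$ and, for every finite subgroup $H$, a unital $H$-equivariant copy of $M_H$.
Let $N_0$ be the closure of their union.
By Theorem \ref{known},(5), the algebra $N_0$ absorbs $A$ non-equivariantly, and it absorbs each $M_H$ up to cocycle conjugacy of $H$-actions.
Therefore $N=N_0\otimes C(X)$ belongs to $\cL$. By Lemma \ref{embed} and reindexing, there is a unital equivariant homomorphism
\begin{equation}\label{NC}
N\otimes C\longrightarrow A_\infty.
\end{equation}

We first embed $A$ unitally into the fixed point algebra $(A_\infty)^G$.
The inclusion $N\to N\otimes A$ is a non-equivariant $KK$-equivalence in $\cL$, and hence a $KK^G$-equivalence.
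By Lemma \ref{functor}, it induces an isomorphism $K_0(\Phi(N))\cong K_0(\Phi(N\otimes A))$.
Since $\Phi(N\otimes A)$ contains $A$ unitally, the class $[1]\in K_0(\Phi(N))$ is divisible by every $p\in\fP$, and it is zero if $A=\cO_2$.

In a properly infinite unital C$^*$-algebra, every $K_0$-class is represented by a full properly infinite projection, which is unique up to equivalence \cite{Cu}.
It follows that $\Phi(N)$ contains unital copies of $\cO_\infty$ and of the $p\times p$ matrices for every $p\in\fP$, or a unital copy of $\cO_2$ if $A=\cO_2$.
By Eq.(\ref{NC}), the same is true of $(A_\infty)^G$, and commuting copies give $A\to(A_\infty)^G$.
Put $B=A\otimes N$, and denote its action by $\beta$. We now have a unital equivariant homomorphism $B\otimes C\to A_\infty$.

Next we embed $(D,\theta)$.
The crossed product $D\rtimes G$ is unital, simple, and nuclear. The class $r\in KK^G(D,A)=KK(D\rtimes G,A)$ preserves the class of the unit, since non-equivariantly $r$ is the inverse of $\iota$.
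By the Kirchberg--Phillips existence theorem \cite{Ph}, it is represented by a unital homomorphism $\psi:D\rtimes G\to A$.
Let $w_g=\psi(\lambda_g)\in A\subset B$, and let $G$ act on $M_2(B)$ by $\Ad(1\oplus w_g)\circ\beta_g$.

Under Morita equivalence, the invariant projections $e_{11}$ and $e_{22}$ represent
$$[1_B]\quad\text{and}\quad((r\circ\iota)\otimes\id_N)\circ[1_B]$$
in $KK^G(\C,B)$.
The morphism $(r\circ\iota)\otimes\id_N$ is idempotent. It is also invertible, being a non-equivariant $KK$-equivalence in $\cL$. Thus it is the identity.
By Lemma \ref{functor}, $e_{11}$ and $e_{22}$ have the same class in $K_0(\Phi(M_2(B)))$.

Both projections are properly infinite there. To see that they are full, consider the isometries
$$v_\pm=\Big(\sum_gw_g^{\pm1}\otimes\xi_n(g)\otimes S_{g,1}\Big)_n\in(B\otimes C)^\infty.$$
Eq.(\ref{QAP}) gives $s\cdot v_+=w_s^*v_+$ and $s\cdot v_-=v_-w_s$ for $s\in G$.
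Thus $v_+e_{21}$ and $v_-e_{12}$ are invariant, and each of $e_{11}$, $e_{22}$ is subequivalent to the other in $\Phi(M_2(B))$. As their sum is $1$, both are full.

Consequently $e_{11}$ and $e_{22}$ are equivalent. This means that there is a unitary $z\in(B\otimes C)^\infty$ with $s\cdot z=w_s^*z$ for all $s$. For $a\in D$, we have
$$s\cdot(z^*\psi(a)z)=z^*w_s\psi(a)w_s^*z=z^*\psi(\theta_s(a))z.$$
We obtain a unital equivariant homomorphism from $D$ to $(B\otimes C)^\infty$, and therefore one from $D$ to $A_\infty$.

Finally, choose a countable free group mapping onto $G$. Lift $\alpha$ to a genuine action of this group, and pull $\theta$ back to it.
By Lemma \ref{model} and Theorem \ref{known},(5), the lifted action absorbs the pull-back of $\theta$ up to cocycle conjugacy.
Passing to outer automorphism groups, we get $[\alpha]=[\alpha\otimes\theta]=[\alpha]+\varepsilon$.
\end{proof}

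\subsection{When $\cF_A(G)$ is a group}
The group $G$ is again an arbitrary countable group.

\begin{theorem}\label{sharp}
The following conditions are equivalent:
\begin{itemize}
\item[$(1)$] $\cF_A(G)$ is a group.
\item[$(2)$] $\cF_A(G)=\cF^0_A(G)$.
\item[$(3)$] $G$ is amenable and torsion-free.
\end{itemize}
When they hold, the sequence {\rm(\ref{seq})} is exact and splits naturally.
\end{theorem}

\begin{proof}
The equivalence of (1) and (2), and the last statement, follow from Theorem \ref{main}. Theorem \ref{Rokhlin} shows that (3) implies (2).

Assume (2), and let $x\in\cE_A(G)$.
Since $f(x)=f(x+\be)$, we obtain $x$ from $x+\be$ by multiplying the unitaries by a scalar 2-cocycle.
On stabilizations, this amounts to tensoring with an action on $\K$. Hence $x\in\cE^0_A(G)$, and so $\cE_A(G)=\cE^0_A(G)$.

In particular, $\id_A\otimes\gamma$ is an amenable action, where $\gamma$ is the quasi-free action above. It has an invariant state, coming from the vacuum state of $\cO_\infty$. Thus $G$ is amenable.

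Suppose that $G$ has a subgroup $H$ of prime order $p$, and let $\chi$ generate $\hat H$.
We claim that $1-\chi$ acts locally nilpotently on $K_*^H(Q)$ for every $G$-algebra $Q$ over $EG$.
Cover $EG/H$ by a sequence of open sets over which the covering is trivial. This gives an increasing sequence of $H$-invariant ideals of $Q$ with dense union, whose subquotients are induced from the trivial group.
On the equivariant K-theory of such a subquotient $\chi$ acts trivially, and the claim follows by exactness and continuity.

Now let $H$ act on $\cO_2$ by multiplying both generators by $\chi$. The Toeplitz extension gives
$$K_0^H(\cO_2)\cong\Z[\hat H]/(1-2\chi)\cong\Z/(2^p-1)\Z,$$
on which $1-\chi=\chi$ acts invertibly.
The $G$-algebra $A\oplus\mathrm{Ind}_H^G\cO_2$ belongs to $\cS$, and $G$ acts trivially on its K-theory. By Theorem \ref{known},(1), it is $KK^G$-equivalent to some $x\in\cE_A(G)$.
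The module $K_0^H(x)$ contains $K_0^H(\cO_2)$ as a direct summand. By the claim, $x\notin\cE^0_A(G)$, which is a contradiction.
\end{proof}

\begin{example}
Since a torus splits stably into spheres, Theorems \ref{main} and \ref{sharp} give
$$\cF_A(\Z^n)\cong H^3(\Z^n,K_0^\#(A))\oplus\bigoplus_{k\geq2}H^{2k+1}(\Z^n,R).$$
This solves the extension problem in \cite[Theorem 4.15,(1)]{I}.

For an example that is neither amenable nor torsion-free, take $G=SL_2(\Z)$ and $A=M_{6^\infty}\otimes\cO_\infty$.
The reduced integral homology of $G$ is $\Z/12\Z$ in odd degrees and $0$ in even degrees. Hence $\ker\delta_1=0$ and $H^3(G,K_0^\#(A))\cong H^3(G,\T)\cong\Z/12\Z$.
There are exactly twelve conjugacy classes of amenable locally Rokhlin $G$-kernels of $A$, one for each obstruction class.
\end{example}

\section{Comments}
1. When $G$ has torsion or is not amenable, we have not classified all $G$-kernels up to conjugacy.
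Theorem \ref{main} shows that every additive invariant with values in a group factors through $(\rho,\tob)$, so a finer classification needs invariants of a different kind.
Meyer's analysis of groups of prime order \cite{Me21} indicates how complicated they can be.

2. If $G$ is not exact, or if some finite subgroup has order not invertible in $R$, we have no intrinsic description of the $G$-kernels in $\cF^0_A(G)$ with non-trivial obstruction class.
For those coming from cocycle actions, the argument in the proof of Theorem \ref{sharp} gives one: $f^{-1}(\cF^0_A(G))=\cE^0_A(G)$.

\end{document}
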